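\documentclass[12pt,notitlepage]{amsart}
\usepackage{latexsym,amsfonts,amssymb,amsmath,amsthm}
\usepackage[inner=1.0in,outer=1.0in,bottom=1.0in,top=1.0in]{geometry}

\newcommand{\mz}{\ensuremath{\mathbb Z}}
\newcommand{\mr}{\ensuremath{\mathbb R}}
\newcommand{\mc}{\ensuremath{\mathbb C}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Zeros of Hecke eigenforms and their derivatives near the cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the height at which the zeros of a Hecke cusp form of weight $k$ become random. For almost all forms, the zeros at height $\sqrt{k}/(\log k)^{\alpha}$ have the local statistics of the Gaussian entire function when $1/2<\alpha<3/2$, and do not when $0<\alpha<1/2$. The same holds for the high derivatives of every fixed eigenform, such as the Ramanujan delta function.
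\end{abstract}

\maketitle

\section{Introduction}
Natural families of modular forms arrange their zeros in very different ways. The zeros of the Eisenstein series are confined to an arc, by F.~Rankin and Swinnerton-Dyer \cite{RS}, while those of Hecke cusp forms of large weight spread out evenly, by Rudnick \cite{R} and Holowinsky and Soundararajan \cite{HS}. Wood and Young \cite{WY} described this as a dichotomy between pattern and randomness, and raised the question for derivatives. They, and independently Imamo{\=g}lu, Jermann, and T{\'o}th \cite{IJT}, showed that the zeros of $\Delta'$ follow a rigid pattern indexed by the rational numbers.

Equidistribution is only weak evidence of randomness, since a fine lattice is also equidistributed. The random wave conjecture (see Blomer, Khan, and Young \cite{BKY}) predicts that a Hecke cusp form has Gaussian values. In its local form it predicts that the zeros, magnified to unit spacing, look like the zeros of the Gaussian entire function; this model comes from quantum chaos \cite{Ha} \cite{NV}. To our knowledge, no limit law of either kind has been proved for holomorphic Hecke eigenforms, in any part of the fundamental domain. Lester, Matom\"aki, and Radziwi{\l}{\l} \cite{LMR} have counted zeros in shrinking sets, and the fourth moment of Maass forms is the subject of the recent preprint \cite{RW}. On the other hand, Ghosh and Sarnak \cite{GS} discovered that a Hecke cusp form of weight $k$ is patterned above height $\sqrt{k\log k}$, where many of its zeros lie on two vertical lines. See Nordentoft, Petridis, and Risager \cite{NPR} for a related change in the distribution of mass. A single form should therefore display both sides of the dichotomy.

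In this paper, we show that randomness sets in at height about $\sqrt{k/\log k}$, and we prove the local random wave conjecture in a range of heights below this. The results hold for almost all eigenforms of each large weight, together with their derivatives, and for the high derivatives of every fixed eigenform. They concern one form at a time, and the only random object is the point at which we look. Our method stops at height $\sqrt{k}/(\log k)^{3/2}$, and we prove nothing about compact parts of the fundamental domain. The precise statements are Theorems \ref{thm:gaussian}, \ref{thm:holes}, and \ref{thm:wave}.

\section{Background}
Let
\[
f(z)=\sum_{n=1}^{\infty}\lambda(n)n^{(k-1)/2}e(nz),\qquad \lambda(1)=1,
\]
be a Hecke cusp form of weight $k$ for $SL_2(\mz)$. The function $\lambda$ is real and multiplicative, and $|\lambda(n)|\le d(n)$ by Deligne's theorem. For $m\ge0$ put
\[
F=(2\pi i)^{-m}f^{(m)},\qquad w=k+2m,
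\]
so that $F$ is a quasimodular form of weight $w$. For example, $f=\Delta$ and $m=1$ give $F=\Delta E_2$.

We call a sequence of pairs $(f,m)$ with $w\to\infty$ \emph{regular} if for every $j\ge1$ there is $\theta_j>0$ such that, uniformly along the sequence,
\begin{equation}
\label{eq:regular}
\sum_{p\le Z}\lambda(p^j)\ll_j \frac{Z}{(\log Z)^2}\qquad\text{for }\log\log w\le Z\le w^{\theta_j}.
\end{equation}
Recall that $\lambda(p^j)$ is the $j$th orthonormal polynomial in $\lambda(p)$ for the Sato--Tate measure $d\mu_{ST}=\frac1{2\pi}\sqrt{4-t^2}\,dt$ on $[-2,2]$.

\begin{myprop}
\label{prop:regular}
A sequence with $f$ fixed and $m\to\infty$ is regular. There are also sets $B_k$, containing a proportion $1-o(1)$ of the Hecke cusp forms of weight $k$, such that every sequence with $k\to\infty$, $f\in B_k$, and $0\le m\le k^{O(1)}$ is regular.
\end{myprop}
\begin{proof}
The symmetric powers of $f$ are automorphic and cuspidal by Newton and Thorne \cite{NT}. The first claim follows from the prime number theorem for their $L$-functions \cite[Theorem 5.13]{IK}.

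By the Eichler--Selberg trace formula, the average of $\lambda(n)$ over the forms of weight $k$ is $n^{-1/2}1_{n=\square}+O(n/k)$. Hence the sum in \eqref{eq:regular} has mean square $\ll_j Z+Z^{2j+2}/k\ll Z$ for $Z\le k^{1/(2j+1)}$, and exceeds $Z^{9/10}$ in absolute value for a proportion $O_j(Z^{-4/5})$ of the forms. These proportions add up to $o(1)$ as $Z$ runs over the squares exceeding $\frac12\log\log k$. Between consecutive squares the sum changes by $O_j(Z^{1/2})$. A diagonal argument in $j$ now gives $B_k$.
\end{proof}

We shall use two upper bounds from sieve theory. If $g$ is multiplicative and $0\le g(n)\le d(n)^B$, then Shiu's theorem \cite{Sh} gives
\begin{equation}
\label{eq:Shiu}
\sum_{n\le Z}g(n)\ll_B Z\exp\Big(\sum_{p\le Z}\frac{g(p)-1}{p}\Big).
\end{equation}
Next suppose only that $g\ge 0$ and $g(ab)\le d(a)^Bg(b)$ for coprime $a,b$. Let $r_1,\dots,r_j$ be distinct integers with $|r_i|\le\sqrt Z$, and let $D$ be the product of their differences. Henriot \cite[Theorem 5 and Corollary 1]{He} showed that
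\begin{equation}
\label{eq:Henriot}
\sum_{Z<n\le2Z}\prod_{i=1}^jg(n+r_i)\ll Z\prod_{p|D}\Big(1+\frac1p\Big)^{C}\Big(\frac1{\log Z}\sum_{a\le Z}\frac{g(a)}a\Big)^j,
\end{equation}
where $C$ and the implied constant depend only on $B$ and $j$.

The \emph{Gaussian entire function} is
\[
\mathcal G(u)=\sum_{n=0}^\infty \xi_n\frac{u^n}{\sqrt{n!}},
\]
where the $\xi_n$ are independent standard complex Gaussians. Its covariance is $e^{u\overline{u'}}$, and its zeros form a stationary point process of density $1/\pi$. Sodin and Tsirelson \cite{ST} proved that for some $c>0$ and all $R\ge1$,
\begin{equation}
\label{eq:ST}
\Prob(\mathcal G\text{ has no zero in }|u|<R)\le e^{-cR^4}.
\end{equation}
Convergence in distribution refers to the vague topology for point sets (counted with multiplicity), and to locally uniform convergence for holomorphic functions.

\section{A heuristic for the zeros of $F(z)$}
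\label{section:heuristic}
Fix $\alpha>0$, put $Y=\sqrt w/(\log w)^\alpha$, and choose $z=x+iy$ at random, with respect to hyperbolic measure, from the band
\[
\mathcal B_\alpha=\{-\tfrac12\le x\le\tfrac12,\ \tfrac12Y\le y\le Y\}.
\]
We study the zeros of $F$ as seen from $z$, that is, the random set
\[
\mathcal Z_z=\Big\{\frac{\sqrt w}{2y}(z_0-z):F(z_0)=0\Big\}.
\]

The following notation is used throughout:
\[
T=\sqrt{\frac{w-1}2},\quad \nu=\frac{T^2}{2\pi y},\quad X=\frac{T^2}{2\pi Y},\quad H=\frac XT,\quad L=\log X,\quad \ell=\log L.
\]
Then $x$ and $\nu$ are independent, $\nu$ is uniform on $[X,2X]$, and $H\asymp L^\alpha$. Set $t_n=T(n/\nu-1)$ and $W(t)=(1+t/T)^{T^2}e^{-Tt}$. Substituting in the Fourier expansion gives, for $|\zeta|<T$,
\begin{equation}
\label{eq:local}
e^{-iT\zeta}F\Big(z+\frac{y\zeta}T\Big)=\Big(\frac\nu e\Big)^{T^2}\sum_{n=1}^\infty\lambda(n)W(t_n)e^{it_n\zeta}e(nx).
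\end{equation}
Here $W(t)\to e^{-t^2/2}$ locally uniformly, and
\begin{equation}
\label{eq:W}
W(t)\le\exp\big(-\tfrac14\min(t^2,T|t|)\big)\qquad(t>-T).
\end{equation}

So about $H$ terms contribute to \eqref{eq:local}. If the $\lambda(n)$ were independent Gaussians, as in the random model of \cite{GS}, we would find the zeros of $\mathcal G$ for every $\alpha>0$. However, the true coefficients vary greatly in size. The moments of the Sato--Tate measure are
\begin{equation}
\label{eq:moments}
\mathfrak m(\beta)=\int|t|^\beta d\mu_{ST}=\frac{\Gamma(\beta+1)}{\Gamma(\frac\beta2+1)\Gamma(\frac\beta2+2)},\qquad\text{so}\qquad\int t^2\log(t^2)\,d\mu_{ST}=2\mathfrak m'(2)=\frac12.
\end{equation}
As we shall see, this means that almost all of $\sum\lambda(n)^2$ comes from integers with $\lambda(n)^2\approx L^{1/2}$, which have density about $L^{-1/2}$. Only about $L^{\alpha-1/2}$ terms of \eqref{eq:local} should matter, and one expects a transition at $\alpha=1/2$, like the freezing transition in Derrida's random energy model \cite{D}. Our main results confirm this.

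\begin{mytheo}
\label{thm:gaussian}
Let $1/2<\alpha<3/2$. Along any regular sequence, $\mathcal Z_z$ converges in distribution to the zero set of the Gaussian entire function.
\end{mytheo}

\begin{mytheo}
\label{thm:holes}
Let $0<\alpha<1/2$. For any regular sequence there is $C>0$ such that, for every $R\ge1$,
\[
\liminf_{w\to\infty}\Prob(\mathcal Z_z\text{ has no point in }|u|<R)\ge e^{-CR^2}.
\]
In particular, $\mathcal Z_z$ does not converge to the zero set of the Gaussian entire function along any subsequence.
\end{mytheo}

By Proposition \ref{prop:regular}, both theorems apply to almost all Hecke cusp forms (take $m=0$), and to the explicit sequence $\Delta',\Delta'',\Delta''',\dots$. Theorem \ref{thm:wave} below refines Theorem \ref{thm:gaussian} by giving the limit law of the function itself.

A proof of Theorem \ref{thm:gaussian} by moments would need cancellation in the correlations $\sum_n\lambda(n+r_1)\cdots\lambda(n+r_j)$ for all $j$. Our proof uses no information about the signs of $\lambda(n)$. We show that if a trigonometric sum is not Gaussian, then its frequencies contain a set from a short list that is fixed in advance. The integers with large $|\lambda(n)|$ have an unusual number of certain prime factors, and this makes it very unlikely that they contain any set on the list. The restriction $\alpha<3/2$ arises because we impose congruence conditions on about $L^{\alpha-1/2}$ integers at once, and the total modulus must be less than $X$. We do not expect any change in the zeros at $\alpha=3/2$.

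\section{A sparse set of integers}
From now on we fix a regular sequence and write $h(n)=\lambda(n)^2$. Implied constants may depend on the sequence and on $\alpha$. By \eqref{eq:regular} and partial summation, estimating the primes above $w^{\theta_j}$ trivially, we have
\begin{equation}
\label{eq:primes1}
\sum_{P<p\le P'}\frac{\lambda(p^j)}p\ll_j1\qquad(\log\log w\le P<P'\le4X).
\end{equation}
The primes below $\log\log w$ have reciprocal sum $o(\ell)$. Approximation by polynomials therefore gives, for continuous $\varphi$,
\begin{equation}
\label{eq:primes2}
\sum_{P<p\le P'}\frac{\varphi(\lambda(p))}p=\int\varphi\,d\mu_{ST}\sum_{P<p\le P'}\frac1p+o(\ell)\qquad(1\le P<P'\le4X),
\end{equation}
uniformly for $\varphi$ in a compact family. In particular
\[
\cE:=\exp\Big(\sum_{p\le X}\frac{h(p)-1}p\Big)=L^{o(1)},\qquad \mu:=\sum_{p\le X}\frac{h(p)\log h(p)}p=\big(\tfrac12+o(1)\big)\ell.
\]

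We first record a supply of integers at which $\lambda$ is not small.
\begin{mylemma}
\label{lemma:rough}
There is $c_0>0$ with the following property. If $X^{1/2}\le Z\le2X$ and $L^{-1/4}\le\delta\le1$, then $(Z,(1+\delta)Z]$ contains at least $c_0\delta Z/L$ integers $b$ that have $|\lambda(b)|\ge c_0$ and no prime factor $\le X^{c_0}$. Furthermore,
\begin{equation}
\label{eq:lower}
\sum_{\nu<n\le(1+\delta)\nu}h(n)\gg\delta X\cE\qquad(X\le\nu\le2X).
\end{equation}
\end{mylemma}
\begin{proof}
Fix $j\ge2$ with $2/(j+1)<\theta_2$, and call $p$ good if $h(p)\ge1/2$. We have $h(p)=1+\lambda(p^2)\le4$. By \eqref{eq:regular} and the prime number theorem, at least $1/8$ of the primes in $(P,(1+\delta)P]$ are good whenever $Z^{1/(j+1)}\le P\le Z^{2/(j+1)}$. Choose good primes $p_1<\dots<p_{j-1}$ in $(Z^{1/(j+1)},Z^{1/(j+1/2)}]$, and then a good prime $p_j$ in $(P,(1+\delta)P]$ with $P=Z/(p_1\cdots p_{j-1})$. Necessarily $p_j>p_{j-1}$, so we obtain $\gg\delta Z/L$ distinct products $b=p_1\cdots p_j$. This proves the first claim.

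Let $\vartheta=\min(c_0,1/20)$, and let $a$ run over squarefree products of primes $\le X^\vartheta$. Then $\sum h(a)/a\asymp L\cE$, and with these weights the mean of $\log a$ is at most $4\vartheta L+O(1)$. So at least half of the sum comes from $a\le X^{1/2}$. Summing over the integers $n=ab$ gives \eqref{eq:lower}.
\end{proof}

From here until Section \ref{section:holes} we assume $1/2<\alpha<3/2$, and we fix
\[
0<\gamma<\tfrac1{20}\min(\alpha-\tfrac12,\tfrac32-\alpha).
\]
Let $\cQ$ be the set of primes $L^2<p\le\exp(L^\gamma)$ with $h(p)\ge3$. By \eqref{eq:primes2}, $\Lambda:=\sum_{p\in\cQ}1/p\asymp\ell$. Write $\omega(n)$ for the number of primes dividing $n$, and $\omega_\cQ(n)$ for the number of these in $\cQ$. Define $\cS$ to be the set of $n$ such that
\begin{equation}
\label{eq:S}
|\log h(n)-\mu|\le\ell^{3/5},\qquad\omega(n)\le2\ell,\qquad\omega_\cQ(n)\ge2.9\Lambda.
\end{equation}
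The role of the constant $2.9$ is that it lies between $e$ and $3$.

\begin{mylemma}
\label{lemma:heavy}
Uniformly for $X^{1/2}\le Z\le4X$, we have $\sum_{n\le Z}h(n)\ll Z\cE$, and the terms with $n\notin\cS$ contribute $o(Z\cE)$.
\end{mylemma}
\begin{proof}
The first claim is \eqref{eq:Shiu}. For $u=\pm\ell^{-1/2}$ we have $h(p)^{1+u}=h(p)+uh(p)\log h(p)+O(u^2)$, so \eqref{eq:Shiu} gives $\sum_{n\le Z}h(n)^{1+u}e^{-u\mu}\ll Z\cE$. Hence the integers that fail the first condition in \eqref{eq:S} contribute $\ll Z\cE\exp(-\ell^{1/10})$. Applying \eqref{eq:Shiu} to $h(n)2^{\omega(n)}$ shows that those failing the second contribute $\ll Z\cE L^{1-2\log2+o(1)}$. Applying it to $h(n)e^{-u\omega_\cQ(n)}$ with $u=1/100$ shows that those failing the third contribute $\ll Z\cE\exp\big((2.9u-3+3e^{-u})\Lambda\big)=o(Z\cE)$.
\end{proof}

\begin{mylemma}
\label{lemma:CRT}
There is $c_1>0$ such that, for any distinct integers $r_1,\dots,r_j$ in $[-L^2/2,L^2/2]$ with $j\le L^{1-2\gamma}$,
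\[
\Prob\big(\lfloor\nu\rfloor+r_i\in\cS\text{ for all }i\big)\ll L^{-c_1j}.
\]
The implied constant does not depend on $j$.
\end{mylemma}
\begin{proof}
Put $s=\lceil2.9\Lambda\rceil$. If the event occurs, then each $\lfloor\nu\rfloor+r_i$ has a divisor $d_i$ that is a product of $s$ distinct primes of $\cQ$. The $d_i$ are pairwise coprime because these primes exceed $L^2$, and $d_1\cdots d_j\le\exp(jsL^\gamma)\le X$. Given the $d_i$, the integer $\lfloor\nu\rfloor$ lies in a single class modulo $d_1\cdots d_j$. So the probability is $\ll(\Lambda^s/s!)^j\le(e/2.9)^{sj}$, and $s\gg\ell$.
\end{proof}

\section{The mean square of $\lambda$ in short intervals}
We need to know that the mass of \eqref{eq:local} is spread evenly over the frequencies. Let $U=L^{1/4}$, fix a smooth compactly supported $\phi_0\ge0$ of integral $1$ that is positive on $[0,1]$, and put
\[
\sigma(\nu)=\frac U{\nu\cE}\sum_nh(n)\phi_0\big(U(n/\nu-1)\big).
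\]
Then $\sigma(\nu)\gg1$ by \eqref{eq:lower}, and $\E\sigma(\nu)\ll1$ by Lemma \ref{lemma:heavy}.

\begin{myprop}
\label{prop:short}
For every fixed smooth compactly supported $\phi$,
\[
\E\Big|\frac T{\nu\cE}\sum_nh(n)\phi(t_n)-\sigma(\nu)\int_\mr\phi\Big|\longrightarrow0.
\]
\end{myprop}
For fixed $f$, this says that the Rankin--Selberg asymptotic holds in almost all intervals of length $(\log X)^{1/2+\varepsilon}$. Mangerel \cite{M} proved it for lengths that grow faster than $\log X$. We follow the method of Matom\"aki and Radziwi{\l}{\l} \cite{MR}, and gain by first restricting to $\cS$; a similar restriction is used for divisor functions in \cite{MRT}.

We quote three estimates \cite[Lemmas 8, 9, and 11]{MR}. Let $\cT\subset[-X,X]$ be $1$-separated, and let $A(t)=\sum_{P<p\le2P}a_pp^{-1-it}$ with $|a_p|\le1$. Then
\begin{gather}
\label{eq:MR8}
\#\{t\in\cT:|A(t)|\ge V^{-1}\}\ll V^2X^{2(\log V+\ell)/\log P},\\
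\label{eq:MR9}
\sum_{t\in\cT}\Big|\sum_{n\le Z}a_nn^{-it}\Big|^2\ll(Z+|\cT|X^{1/2})L\sum_{n\le Z}|a_n|^2,\\
\label{eq:MR11}
\sum_{t\in\cT}|A(t)|^2\ll(\log P)^{-2}\big(1+|\cT|L^2\exp(-L^{-3/4}\log P)\big),
\end{gather}
where in \eqref{eq:MR9} the $a_n$ are arbitrary. We also need a pointwise bound.

\begin{mylemma}
\label{lemma:Halasz}
If $X^{1/2}\le Z\le4X$ and $L^{1/8}\le|t|\le X$, then $\sum_{n\le Z}h(n)n^{-it}\ll ZL^{-1/15}$.
\end{mylemma}
\begin{proof}
The coefficients of the logarithmic derivative of $\sum h(n)n^{-s}$ are bounded by $4$ times the von Mangoldt function. Hal\'asz's theorem, in the form \cite[Corollary 1.2]{GHS}, therefore bounds our sum by
\[
ZL^{-1+o(1)}\Big(1+\max_{|u|\le(\log Z)^4}\frac1{1+|u|}\exp\sum_{p\le X}\frac{h(p)\cos((t+u)\log p)}p\Big).
\]
Put $v=t+u$. If $|v|\le1$ then $|u|\gg L^{1/8}$, and the trivial bound $L^{1+o(1)}$ for the exponential suffices. If $|v|>1$, consider the primes $\exp(L^{3/4})<p\le X$. By the Vinogradov--Korobov zero-free region, $\sum p^{-1-iv}$ and $\sum p^{-1-2iv}$ are bounded over this range. Cauchy's inequality and \eqref{eq:primes2} show that these primes contribute at most
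\[
\Big(\sum\frac{(h(p)-1)^2}p\Big)^{1/2}\Big(\sum\frac{\cos^2(v\log p)}p\Big)^{1/2}+O(1)=\Big(\frac1{4\sqrt2}+o(1)\Big)\ell
\]
to the exponent. The other primes contribute at most $(\frac34+o(1))\ell$, and $\frac34+\frac1{4\sqrt2}<\frac{14}{15}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
The expression inside the absolute value is
\begin{equation}
\label{eq:conv}
\frac1\cE\sum_n\frac{h(n)}nK\Big(\log\frac n\nu\Big),\qquad K(v)=Te^v\phi(T(e^v-1))-Ue^v\phi_0(U(e^v-1))\int_\mr\phi.
\end{equation}
The kernel $K$ has integral zero and is supported in $|v|\ll1/U$, so only $X/2<n\le4X$ occur. We have $\|K\|_1\ll1$ and, for every $j$,
\begin{equation}
\label{eq:Khat}
\widehat K(t):=\int_\mr K(v)e^{itv}dv\ll_j\min\big(|t|/U,\,1,\,(T/|t|)^j\big).
\end{equation}

We begin by extracting three prime factors. Fix a large $B$, and let $\cP_1,\cP_2,\cP_3$ be the sets of primes in
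\[
(L^{\gamma/B},L^\gamma],\qquad(L^{20},L^{20B}],\qquad(X^{1/(10B)},X^{1/10}].
\]
By \eqref{eq:primes1}, $\Lambda_i:=\sum_{p\in\cP_i}h(p)/p=\log B+O(1)$. Define
\[
h^*(n)=\frac1{\Lambda_1\Lambda_2\Lambda_3}\sum_{\substack{n=p_1p_2p_3b\\p_i\in\cP_i,\ b\in\cS}}h(p_1)h(p_2)h(p_3)h(b).
\]
We claim that, with an implied constant independent of $B$,
\begin{equation}
\label{eq:TK}
\sum_{n\le4X}|h(n)-h^*(n)|\ll\big((\log B)^{-1/2}+o(1)\big)X\cE.
\end{equation}
By Lemma \ref{lemma:heavy} we may drop the condition $b\in\cS$ in proving this. Let $g$ be the multiplicative function with $g(p^j)=(j+1)^4$ for $p\in\bigcup\cP_i$, and $g(p^j)=h(p^j)$ otherwise. It majorizes both functions, and $\sum_{p\le X}(g(p)-h(p))/p\ll_B1$. Since $g(p^2n)\le81g(n)$ for $p\in\bigcup\cP_i$, the integers divisible by the square of such a prime contribute $o(X\cE)$, by \eqref{eq:Shiu}. For the remaining integers the difference is $h(n)|1-\prod_i\omega_{\cP_i}(n)/\Lambda_i|$. Now \eqref{eq:Shiu} gives
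\[
\sum_{n\le4X}h(n)\exp\big(\pm\Lambda_i^{-1/2}(\omega_{\cP_i}(n)-\Lambda_i)\big)\ll X\cE,
\]
and \eqref{eq:TK} follows by H\"older's inequality.

Since $B$ is arbitrary, it suffices to show that \eqref{eq:conv}, with $h^*$ in place of $h$, tends to zero in mean square for each fixed $B$. Split each $\cP_i$ into dyadic blocks $(P_i,2P_i]$, noting that $\sum_{P_i}1/\log P_i\ll1$. Put
\[
Q_i(t)=\log P_i\sum_{\substack{P_i<p\le2P_i\\p\in\cP_i}}\frac{h(p)}{p^{1+it}},\qquad R(t)=\frac1\cE\sum_{\substack{X/16<bP_1P_2P_3\le4X\\b\in\cS}}\frac{h(b)}{b^{1+it}},\qquad D(t)=\sum_{P_3}\frac{Q_3(t)R(t)}{\log P_3}.
\]
All of these are $O(1)$. By Plancherel's theorem, we must show that uniformly in $P_1$ and $P_2$,
\[
\int_\mr|\widehat K\,Q_1Q_2D|^2dt=o(1).
\]
The tool is the mean value bound, obtained from the Fej\'er kernel,
\begin{equation}
\label{eq:MVT}
\int_{-T_1}^{T_1}\Big|\sum_{n\asymp Z}\frac{c(n)}{n^{1+it}}\Big|^2dt\ll\frac{T_1}{Z^2}\sum_{|n-n'|\ll Z/T_1}|c(n)c(n')|.
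\end{equation}
By \eqref{eq:S}, the product of $D$ with boundedly many factors $Q_1$ and $Q_2$ has coefficients
\[
0\le c(n)\le L^{o(1)}\min(g(n),L^{1/2}).
\]
Together with \eqref{eq:Khat}, this shows that $|t|>T_1:=TL^\gamma$ contributes $o(1)$. We divide the range $|t|\le T_1$ into three parts.

First suppose that $|Q_1|\le P_1^{-1/100}$. Apply \eqref{eq:MVT} to $Q_2D$, with $Z=X/P_1$. Since $Z/T_1\ge L^{1/2}$, the diagonal gives $L^{o(1)}$. So do the other terms, by \eqref{eq:Henriot} for $g$. This part contributes $P_1^{-1/50}L^{o(1)}=o(1)$.

Next suppose that $|Q_1|>P_1^{-1/100}$ and $|Q_2|\le P_2^{-1/10}$. Choose the least $j$ with $P_1^j\ge P_2$, so that $j\ll1$ and $P_1^j\le P_2^2$. Then $|Q_1Q_2D|^2\le P_2^{-4/25}|Q_1^{j+1}D|^2$. The last polynomial has length $\gg X\ge T_1$, so by \eqref{eq:MVT} this part contributes $P_2^{-4/25}L^{1+o(1)}=o(1)$.

Finally suppose that $|Q_2|>P_2^{-1/10}$. It suffices to show that $\sum_{t\in\cT}|\widehat KQ_3R|^2=o(1)$, uniformly in $P_3$ and in the $1$-separated subset $\cT$ of this part. By \eqref{eq:MR8}, $|\cT|\le X^{3/10+o(1)}$. Since $R$ has length at least $X^{9/10-o(1)}$, \eqref{eq:MR9} gives $\sum_\cT|R|^2\ll L^3$. We may thus discard the points with $|Q_3|\le L^{-2}$. By \eqref{eq:MR8} only $L^{O(1)}$ points remain, and over these $\sum|Q_3|^2\ll1$ by \eqref{eq:MR11}. To finish, note that $\widehat K(t)R(t)=o(1)$ uniformly. This follows from \eqref{eq:Khat} when $|t|\le L^{1/8}$, and otherwise from Lemmas \ref{lemma:heavy} and \ref{lemma:Halasz} and partial summation.
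\end{proof}

\section{The frequencies of a non-Gaussian sum}
This section does not involve modular forms. For $r\in\mz$, let $\chi_r(\theta,x)=e(\theta+rx)$, a character of $(\mr/\mz)^2$. Integrals and inner products are taken over this torus. Following Salem and Zygmund \cite{SZ}, we measure how far $\re\sum a_r\chi_r$ is from being Gaussian by the distance from $1$ of the integral of
\[
\Pi=\prod_{r\in S}\big(1+i\re(a_r\chi_r)\big).
\]
Fix $A\ge 1$ and $\gamma>0$. Let $N$ be large, $1\le M\le N$, and $J=(\log N)^{2/3}$. We call complex numbers $(a_r)_{r\in S}$, with $S\subset[-N,N]\cap\mz$, \emph{admissible} if
\begin{enumerate}
\item[(a)] $\sum_{r\in S}|a_r|^2\le A$;
\item[(b)] $2^{-J}\le M^{1/2}|a_r|\le2^J$ for all $r\in S$;
\item[(c)] every integer has at most $MN^{-\gamma}$ representations as $r\pm r'$ with distinct $r,r'\in S$.
\end{enumerate}

\begin{myprop}
\label{prop:container}
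Fix $\varepsilon>0$. There are families $\cT_j$ $(j\ge1)$ of $j$-element subsets of $[-N,N]\cap\mz$, depending only on $N,M,A,\gamma,\varepsilon$, with
\[
|\cT_j|\le\exp\big(O(j(\log N)^{5/6})\big),
\]
such that if $(a_r)_{r\in S}$ is admissible and $|\int\Pi-1|>\varepsilon$, then $S$ contains a member of some $\cT_j$. The implied constant depends only on $A,\gamma,\varepsilon$.
\end{myprop}
The idea is that a small random sample of the terms of a non-Gaussian sum predicts the positions of many other terms. This is modeled on the container method \cite{BMS} \cite{SaT}. The principle that sparse random frequencies force good behavior for all coefficients at once goes back to Bourgain's work on $\Lambda(p)$ sets \cite{B}.

\begin{proof}
We first find many frequencies at which a partial product has a large Fourier coefficient. Split $S$ into layers $S_n=\{r:2^{-n-1}<|a_r|\le2^{-n}\}$. By (b), $n$ runs over $O(J)$ values. Let $K_n=\sum_{n'\le n}|S_{n'}|$ and $\eta_n=4^{-n}K_n+1/J$. By (a), $\sum_n\eta_n\ll1$.

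We pass from $1$ to $\Pi$ by switching on the layers in turn, starting with the largest coefficients. For a given $n$ and $0\le s\le1$, let $c_r=a_r$ on the earlier layers and $c_r=sa_r$ on $S_n$. Let $S'$ be the union of these layers, so that $|S'|=K_n$, and put
\[
v_r=\re(c_r\chi_r),\qquad\Phi=\prod_{r\in S'}(1+iv_r).
\]
Subscripts on a product will indicate omitted factors. For $r\in S_n$, choose $\psi_r\in\{\chi_r,\overline{\chi_r}\}$ to maximize $b_r=|\langle\Phi_r,\psi_r\rangle|$. Then
\[
\Big|\frac d{ds}\int\Phi\Big|\le2^{-n}\sum_{r\in S_n}b_r.
\]
Since $|\int\Pi-1|>\varepsilon$, we can fix $n$ and $s$ such that the right hand side is at least $2c\eta_n$, where $c=c(A,\varepsilon)>0$. Put
\[
\tau=c2^{-n},\qquad E=\{r\in S_n:b_r\ge\tau\}.
\]
The terms with $r\notin E$ contribute at most $c\eta_n$. We also have $\|\Phi\|_\infty\ll1$ and $\|\Phi-\Phi_r\|_\infty\ll|a_r|$, so $\sum b_r^2\ll1$ by Bessel's inequality. Cauchy's inequality now gives $|E|\gg4^n\eta_n^2$, and hence
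\begin{equation}
\label{eq:E}
|E|\gg K_n/J,\qquad\tau^2|E|\gg J^{-2}.
\end{equation}

Next we recover most of $E$ from a sample. Put $\delta=(\log N)^{-5/6}$, and let $R$ contain each element of $S'$ independently with probability $\delta$. Define
\[
\Psi=\prod_{r\in R}(1+iv_r/\delta).
\]
Then $\E\Psi_r=\Phi_r$ and $\E|\Psi|^2=\prod_{r\in S'}(1+v_r^2/\delta)\le e^{A/\delta}$. Adding an element $r'\ne r$ to $R$ changes $\Psi_r$ by $iv_{r'}\Psi_{r,r'}/\delta$. The Efron--Stein inequality \cite{ES} (the variance is at most the sum of the expected variances in each coordinate) gives
\[
\operatorname{Var}\langle\Psi_r,\psi_r\rangle\le\frac1\delta\sum_{r'\ne r}|a_{r'}|^2\sum_\pm\E\big|\langle\Psi_{r,r'},\psi_r\chi_{r'}^{\pm1}\rangle\big|^2.
\]
The event $r,r'\notin R$ is independent of $\Psi_{r,r'}$, and on it $\Psi_{r,r'}=\Psi$. So we may replace $\Psi_{r,r'}$ by $\Psi$ at the cost of a factor $(1-\delta)^{-2}$. Now sum over $r\in E$. By (c), each character occurs $O(MN^{-\gamma})$ times. By (b) and Parseval's identity,
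\[
\sum_{r\in E}\operatorname{Var}\langle\Psi_r,\psi_r\rangle\ll\delta^{-1}4^JN^{-\gamma}e^{A/\delta}=N^{-\gamma+o(1)}=o(\tau^2|E|).
\]
By Chebyshev's inequality, the expected number of $r\in E$ with either $r\in R$ or $|\langle\Psi_r,\psi_r\rangle|<\tau/2$ is $o(|E|)$. By Markov's inequality we can therefore fix $R$ such that
\[
|R|\le10\delta K_n,\qquad\sum_{r\in R}|c_r|^2\le10\delta A,
\]
and such that the set $E'=\{r\in E:|\langle\Psi,\psi_r\rangle|\ge\tau/2\}$ has $j\ge|E|/2$ elements.

Let $\cT_j$ consist of all the sets $E'$ of size $j$ that arise in this way. It remains to count them. For $r\in R$, round the real and imaginary parts of $c_r$ towards zero, to multiples of $N^{-3}$, and let $\Psi'$ be the resulting product. Then
\[
\|\Psi'\|_\infty^2\le e^{10A/\delta},\qquad\|\Psi-\Psi'\|_\infty\le N^{-2+o(1)}\le\tau/4.
\]
So $E'$ is a subset of
\[
C=\big\{r\in\mz:\max_\pm|\langle\Psi',\chi_r^{\pm1}\rangle|\ge\tau/4\big\}.
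\]
By Bessel's inequality and \eqref{eq:E}, $|C|\ll jJ^2e^{10A/\delta}$. Hence $C$ has at most $(e|C|/j)^j=\exp(O(j/\delta))$ subsets of size $j$. The set $C$ is determined by $n$, $R$, and the rounded coefficients. Since $|R|\ll\delta Jj$ by \eqref{eq:E}, there are $\ll J\exp(O(\delta Jj\log N))$ possibilities for these data. Both $1/\delta$ and $\delta J\log N$ equal $(\log N)^{5/6}$, and the result follows.
\end{proof}

\section{The Gaussian values of $F$}
We can now prove a more precise form of Theorem \ref{thm:gaussian}. Write $\|F\|_y^2=\int_0^1|F(x+iy)|^2dx$.

\begin{mytheo}
\label{thm:wave}
Let $1/2<\alpha<3/2$, and let $z$ be a random point of $\mathcal B_\alpha$. Along any regular sequence, the random holomorphic function
\[
\zeta\longmapsto\frac{e^{-iT\zeta}F(z+y\zeta/T)}{\|F\|_y}
\]
converges in distribution to $e^{-\zeta^2/4}\mathcal G(\zeta/\sqrt2)$. In particular, $F(z)/\|F\|_y$ converges to a standard complex Gaussian.
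\end{mytheo}

\begin{proof}[Proofs of Theorems \ref{thm:wave} and \ref{thm:gaussian}]
For a function $\phi:\mr\to\mc$, put
\[
G_\phi=\Big(\frac T{\nu\cE\sigma(\nu)}\Big)^{1/2}\sum_{X/2<n\le4X}\lambda(n)\phi(t_n)e(nx).
\]
A change of variable shows that $\E|\phi(t_n)|^2\ll T^{-1}\|\phi\|_2^2$ for each of these $n$. Since $\sigma(\nu)\gg1$, Lemma \ref{lemma:heavy} gives
\begin{equation}
\label{eq:L2}
\E|G_\phi|^2\ll\|\phi\|_2^2.
\end{equation}
The main step is to show that for fixed smooth compactly supported $\phi$,
\begin{equation}
\label{eq:charfn}
\E\exp(i\re G_\phi)\longrightarrow\exp(-\tfrac14\|\phi\|_2^2).
\end{equation}

Discard from $G_\phi$ the terms with $n\notin\cS$ or $|\phi(t_n)|<1/\ell$. As in \eqref{eq:L2}, their sum has mean square $o(1)$. With $n_0=\lfloor\nu\rfloor$, write what remains as
\[
\sum_{r\in S}a_re((n_0+r)x),\qquad S\subset[-N,N],
\]
where $N$ is a suitable constant multiple of $H$. Here $S$ and the $a_r$ depend only on $\nu$. Put $M=H\cE e^{-\mu}=NL^{-1/2+o(1)}$ and $A=\|\phi\|_2^2+1$.

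We check that $(a_r)$ is admissible with probability $1-o(1)$. By Proposition \ref{prop:short}, $\sum|a_r|^2\to\|\phi\|_2^2$ in probability, which gives (a). With probability $1-o(1)$ we have $\sigma(\nu)\le\ell$, and then $M|a_r|^2=\exp(O(\ell^{3/5}))$ by \eqref{eq:S}. Since $J\asymp\ell^{2/3}$, this gives (b).

For (c), consider the $8$-tuples of distinct integers in $[-N,N]$ with $r_1\pm r_2=r_3\pm r_4=r_5\pm r_6=r_7\pm r_8$, all the signs being equal. There are $O(N^5)$ of them. On $\cS$ we have $h(n)\ge L^{1/2-o(1)}$, so by \eqref{eq:Henriot} each tuple lies in $S$ with probability at most $L^{-4+o(1)}$. If (c) fails, then $S$ contains $\gg(MN^{-\gamma})^4$ such tuples, because $MN^{-\gamma}\to\infty$. By Markov's inequality this has probability at most $N^{1+4\gamma}L^{-2+o(1)}=o(1)$.

An admissible $S$ has at most $A4^JM\le L^{1-2\gamma}$ elements. Proposition \ref{prop:container} and Lemma \ref{lemma:CRT} therefore give, for every $\varepsilon>0$,
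\[
\Prob\Big(\Big|\int\Pi-1\Big|>\varepsilon\Big)\ll o(1)+\sum_{j\ge1}\exp\big(O(j\ell^{5/6})-c_1j\ell\big)=o(1).
\]
The product $\Pi(\theta,x)$ has degree $O(N^2)<n_0$ in $x$, so its integral over the torus equals $\int_0^1\Pi(n_0x,x)\,dx$. Put $u_r=\re(a_re((n_0+r)x))$. In the admissible case $\max|a_r|=o(1)$, so $\sum|u_r|^3=o(1)$ and
\[
\int_0^1\Big|\sum u_r^2-\tfrac12\sum|a_r|^2\Big|^2dx\le\sum|a_r|^4=o(1).
\]
Since $e^{iu}=(1+iu)\exp(-u^2/2+O(|u|^3))$ and $|\Pi|\le e^{A/2}$, we obtain
\[
\int_0^1\exp\Big(i\sum u_r\Big)dx=\exp\Big(-\tfrac14\sum|a_r|^2\Big)\int\Pi+o(1).
\]
This proves \eqref{eq:charfn}.

By \eqref{eq:L2}, the limit \eqref{eq:charfn} remains valid if the function on the left varies with $w$ and converges in $L^2(\mr)$ to an arbitrary $\phi$. Let $G(\zeta)$ be $G_\phi$ for $\phi(t)=W(t)e^{it\zeta}$, where $W(t)=0$ for $t\le-T$. Taking linear combinations, we see that the finite-dimensional distributions of $G$ converge to those of a centered complex Gaussian process with covariance
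\[
\int_\mr e^{-t^2}e^{it(\zeta-\overline{\zeta'})}dt=\sqrt\pi\,e^{-(\zeta-\overline{\zeta'})^2/4}.
\]
This process is $\pi^{1/4}e^{-\zeta^2/4}\mathcal G(\zeta/\sqrt2)$. By \eqref{eq:W} and \eqref{eq:L2}, $\E|G(\zeta)|^2$ is locally bounded, so Cauchy's formula and Montel's theorem give tightness. Hence $G$ converges as a random holomorphic function.

Proposition \ref{prop:short} and \eqref{eq:L2} also show that $\int_0^1|G(0)|^2dx\to\sqrt\pi$ in probability. The terms of \eqref{eq:local} outside $(X/2,4X]$ are negligible by \eqref{eq:W}. Dividing \eqref{eq:local} by $\|F\|_y$ now gives Theorem \ref{thm:wave}.

By Hurwitz's theorem, the zero set depends continuously on a function that is not identically zero. A zero $z_0$ of $F$ corresponds to $\zeta/\sqrt2=\sqrt{w-1}\,(z_0-z)/(2y)$, so Theorem \ref{thm:gaussian} follows.
\end{proof}

\section{The zero-free discs of $F$}
\label{section:holes}
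Now suppose that $0<\alpha<1/2$. We shall show that a single term of \eqref{eq:local} often dominates all the others. With $\mathfrak m$ as in \eqref{eq:moments}, the function
\[
I(\beta)=\beta\mathfrak m'(\beta)-\mathfrak m(\beta)+1
\]
increases from $0$ to $1/2$ on $[0,2]$. Fix $0<\beta_0<\beta_1<\beta_2<2$ with $I(\beta_1)<\alpha<I(\beta_2)$, and put $\psi(t)=\min(t^2,t^{\beta_0})$.

\begin{mylemma}
\label{lemma:threshold}
Fix $\eta>0$. For large $w$ there is a number $V=\exp(O(\ell))$ such that
\[
\#\{\tfrac54X<n\le\tfrac74X:|\lambda(n)|\ge c_0V\}\gg\frac{\eta X}H,\qquad\frac1L\sum_{n\le X}\frac{\psi(|\lambda(n)|/V)}n\ll\frac\eta H.
\]
The implied constants do not depend on $\eta$.
\end{mylemma}
\begin{proof}
Let $0<\vartheta\le c_0$ be a small constant. Let $\mathbf a$ be a random squarefree product of primes $\le X^\vartheta$, with $\Prob(\mathbf a=a)$ proportional to $1/a$. For $\beta_1\le\beta\le\beta_2$, let $\Prob_\beta$ be the law with density $|\lambda(\mathbf a)|^\beta/Z_\beta$ with respect to $\Prob$, where $Z_\beta=\E|\lambda(\mathbf a)|^\beta$. Under $\Prob_\beta$, the primes divide $\mathbf a$ independently, with probabilities $|\lambda(p)|^\beta/(p+|\lambda(p)|^\beta)$. Thus $\log|\lambda(\mathbf a)|$ is a sum of independent variables. Call its mean $\log V$.

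By \eqref{eq:primes2}, uniformly in $\beta$, we have $V=L^{\mathfrak m'(\beta)+o(1)}$ and $Z_\beta=L^{\mathfrak m(\beta)-1+o(1)}$, the variance is $\asymp\ell$, and the third absolute moments of the summands add up to $O(\ell)$. By the Berry--Esseen theorem, $\log|\lambda(\mathbf a)|$ lies in any given unit interval with $\Prob_\beta$-probability $O(\ell^{-1/2})$. For a large enough constant $C_1$, it lies in $[\log V,\log V+C_1]$ with $\Prob_\beta$-probability $\gg\ell^{-1/2}$. Put $q=Z_\beta V^{-\beta}\ell^{-1/2}=L^{-I(\beta)+o(1)}$. Returning to $\Prob$, we get
\begin{equation}
\label{eq:tilt}
\Prob(|\lambda(\mathbf a)|\ge V)\gg q,\qquad\E\,\psi(|\lambda(\mathbf a)|/V)\ll q\sum_{j\in\mz}\psi(e^j)e^{-\beta j}\ll q.
\end{equation}
For large $w$, these implied constants do not depend on $\vartheta$. Moreover,
\[
\E\big(1_{|\lambda(\mathbf a)|\ge V}\log\mathbf a\big)\le\sum_{p\le X^\vartheta}\frac{\log p}p\,\Prob(|\lambda(\mathbf a)|\ge V/2)\ll\vartheta Lq.
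\]
So we can fix $\vartheta$ small enough that $\Prob(|\lambda(\mathbf a)|\ge V,\ \mathbf a\le X^{1/2})\gg q$.

Now $\Prob(\mathbf a=a)\asymp1/(aL)$. Multiplying these values of $\mathbf a$ by the integers $b$ of Lemma \ref{lemma:rough} produces $\gg qX$ integers in $(\frac54X,\frac74X]$ with $|\lambda(n)|\ge c_0V$.

For the upper bound write $n=ab$, where $a$ is the product of the primes $\le X^\vartheta$ that divide $n$ exactly once. Then $\psi(|\lambda(n)|/V)\le d(b)^2\psi(|\lambda(a)|/V)$, and $\sum d(b)^2/b\ll1$ over the possible $b\le X$. By \eqref{eq:tilt}, the second expression in the lemma is $O(q)$. Finally, $q$ is continuous in $\beta$, while $Hq\to\infty$ at $\beta_1$ and $Hq\to0$ at $\beta_2$. We choose $\beta$ so that $Hq=\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holes}]
Let $\eta>0$ be small, and let $\mathcal A$ be the set counted in Lemma \ref{lemma:threshold}. Put $g(n)=\psi(|\lambda(n)|/V)$ and
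\[
D(n)=\sum_{0<|r|\le L^2}g(n+r)e^{-|r|/H}.
\]
We have $g\gg1$ on $\mathcal A$, and $g(ab)\le d(a)^2g(b)$ for coprime $a,b$. By \eqref{eq:Henriot} and Lemma \ref{lemma:threshold},
\[
\sum_{n\in\mathcal A}D(n)\ll X\Big(\frac\eta H\Big)^2\sum_{r\ne0}e^{-|r|/H}\prod_{p|r}\Big(1+\frac1p\Big)^{O(1)}\ll\frac{\eta^2X}H\ll\eta|\mathcal A|.
\]
So at least half of the $n\in\mathcal A$ satisfy $D(n)\ll\eta$. If $\eta$ is small, these integers have $D(n)\le1$ and are more than $2H$ apart. Hence, with probability $\gg\eta$, we have $|\nu-n|\le H$ for one of them.

Fix such $\nu$ and $n$. Since $|t_n|\le1$, the $n$th term of the sum in \eqref{eq:local} has absolute value $\gg Ve^{-2R}$ on the disc $|\zeta|\le2R$. Let $G_1(\zeta)$ be the sum of the other terms. For $0<|r|\le L^2$ we have $g(n+r)\le e^{|r|/H}$, and therefore
\[
h(n+r)\le V^2g(n+r)e^{2|r|/(\beta_0H)}.
\]
Also $|r|/H\le2|t_{n+r}|+1$. By \eqref{eq:W}, the terms with $|r|>L^2$ are negligible, and for $|\zeta|\le3R$ we have
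\[
\int_0^1|G_1(\zeta)|^2dx\le V^2D(n)\sup_{t\ge0}e^{-t^2/2+6Rt+(1+2/\beta_0)(2t+1)}+o(V^2)\le\eta V^2e^{O(R^2)}.
\]
By Cauchy's formula, the same bound holds for the mean over $x$ of $\sup_{|\zeta|\le2R}|G_1(\zeta)|^2$.

Now take $\eta=e^{-C_2R^2}$ with $C_2$ large. For at least half of all $x$, the $n$th term exceeds $|G_1|$ throughout $|\zeta|\le2R$, and then $\mathcal Z_z$ has no point in $|u|<R$. This event has probability $\gg\eta$, which proves the first assertion. Having no point in an open disc is a closed condition in the vague topology, so every subsequential limit of $\mathcal Z_z$ obeys the same lower bound. For large $R$ this is incompatible with \eqref{eq:ST}.
\end{proof}

\end{document}
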